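\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem,titlesec}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.6em}{}[.]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
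\newcommand{\op}{\mathrm{op}}
\newcommand{\W}{\mathcal W}
\newcommand{\mean}{\bar\varphi}

\title{Log-Sobolev inequality for the sine-Gordon model\\
at large coupling, uniformly in the volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the massive two-dimensional sine-Gordon model with
$0<\beta<8\pi$ satisfies a logarithmic Sobolev inequality uniformly in
both the lattice spacing and the volume, for a coupling of any size,
when the cosine and the mass term have a common minimum. Uniformity in
the volume was known only for small coupling. Exponential decay of
correlations follows in the same range. For a coupling of either sign,
we prove that the inequality is uniform exactly when the total field
is uniformly sub-Gaussian. This gives a single threshold in the
coupling, and we show that the sign condition cannot be dropped.
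The proof uses an order-preserving Markov chain which alternately adds
white noise to the field and resamples it. The sub-Gaussian bound forces
the influence of distant fields to decay, first in space and then in
time. A comparison with an erasure channel turns this decay into
contraction of relative entropy.
\end{abstract}

\section{Introduction and main result}

We study the Langevin dynamics of the massive sine-Gordon model on a
large two-dimensional torus when the coupling is not small. A
logarithmic Sobolev inequality uniform in the lattice spacing was proved
by Bauerschmidt and Bodineau~\cite{BB} for $\beta<6\pi$, and by
Radu~\cite[Theorem~1.1]{Radu} for all $\beta<8\pi$. In both works the
constant is independent of the volume only if the coupling is small
compared with the mass. Otherwise the lower bound in~\cite{Radu} is
exponentially small in the volume. We remove the smallness assumption.
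Radu's estimates will control short distances, and monotonicity will
control large ones.

Let $m,L>0$, $L/\eps\in\N$ and $\Lambda=(\eps\Z/L\Z)^2$. We use physical
units. Thus $\int f=\int f_x\,dx=\eps^2\sum_xf_x$, the inner product is
$\langle f,g\rangle=\int fg$, its norm is $\|\cdot\|$, and
$\|f\|_1=\int|f|$. Gradients and Hessians in the field refer to this
inner product. With $\Delta$ the nearest-neighbour Laplacian of mesh
$\eps$, $z\in\R$ and $0<\beta<8\pi$, set
\[
 A=-\Delta+m^2,\qquad \alpha=2-\frac\beta{4\pi},\qquad
 V_0(\varphi)=2z\eps^{-\beta/(4\pi)}\int\cos(\sqrt\beta\varphi),
\]
and define the probability measure
\begin{equation}\label{eq:model}
 \nu(d\varphi)=\nu_{\eps,L}(d\varphi)\propto
 e^{-\frac12\langle\varphi,A\varphi\rangle-V_0(\varphi)}\,d\varphi .
\end{equation}
Write $\mathbf D(F)=\E_\nu\|\nabla F\|^2$, and let $\gamma_{\eps,L}$ be
the best constant in
\[
 \Ent_\nu F\le\frac2{\gamma_{\eps,L}}\mathbf D(\sqrt F).
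\]
The measure, the sign of $z$ and the constant are those of~\cite{Radu}.
As there, one may assume that $F$ is smooth and lies between two positive
constants. We compare $\gamma_{\eps,L}$ with the sub-Gaussian constant
of one observable, the total field,
\begin{equation}\label{eq:chi}
 \chi_{\eps,L}=\sup_{t\ne0}\frac2{t^2L^2}\log\E_\nu e^{t\int\varphi}.
\end{equation}
The Herbst argument~\cite[Proposition~5.4.1]{BGL} gives
$\gamma_{\eps,L}\le1/\chi_{\eps,L}$.

\begin{theorem}\label{thm:main}
Let $0<\beta<8\pi$ and $m>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every $z\le0$,
\begin{equation}\label{eq:uniform}
 \inf_{\eps,L>0:\ L/\eps\in\N}\gamma_{\eps,L}>0.
\end{equation}
\item For every $z\in\R$ and $\bar\chi<\infty$ there is
$c=c(\beta,m,z,\bar\chi)>0$ such that $\chi_{\eps,L}\le\bar\chi$ implies
$\gamma_{\eps,L}\ge c$. Hence, along any family of pairs $(\eps,L)$,
$\gamma_{\eps,L}$ is bounded away from zero if and only if
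$\chi_{\eps,L}$ is bounded.
\item There is $g_c=g_c(\beta)\in(0,\infty]$ such that
\eqref{eq:uniform} holds when $zm^{-\alpha}<g_c$ and fails when
$zm^{-\alpha}>g_c$. If $\beta\le7\pi$, then $g_c<\infty$.
\end{enumerate}
\end{theorem}

The case $z<0$ is the Yukawa gas with positive activity. For large $|z|$
its potential has many local minima, but only one global minimum. For
large positive $z$ there are two global minima, and (iii) shows that (i)
does not extend to all real couplings.

The constant in (ii) is not explicit. We do not decide what happens at
$g_c$, and we do not prove that $g_c$ is also the point where the ordinary
susceptibility diverges. Its finiteness is obtained from a phase
transition at fixed lattice spacing. The corresponding transition in the
continuum, predicted by Coleman~\cite{Coleman} for $\beta=4\pi$, is not
proved here.

By (i), the relative entropy along the Langevin dynamics decays at a rate
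independent of $\eps$ and $L$ for every $z\le0$. There is also a uniform
mass gap.

\begin{corollary}\label{cor:gap}
Suppose that $zm^{-\alpha}<g_c$, as is the case for all $z\le0$. There
are $c,C>0$ such that, for all $\eps\le1$, all $L$, and all smooth $F,G$
with bounded gradients which depend on sets of sites at distance $r$,
\[
 |\Cov_\nu(F,G)|\le Ce^{-cr}\sqrt{\mathbf D(F)\mathbf D(G)}.
\]
\end{corollary}

\subsection{The estimates needed at large distances}
The Polchinski criterion of~\cite{BB} asks for a Hessian bound at every
background field. For the $\varphi^4$ and sinh-Gordon models, correlation
inequalities reduce this to zero external field~\cite{BD,ABBD}. Here the
constant external field $\pi m^2/\sqrt\beta$ turns~\eqref{eq:model} into a
translate of the model with coupling $-z$. An estimate uniform in the
external field therefore cannot distinguish the two signs, and
Theorem~\ref{thm:main} shows that they behave differently.

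We use such an estimate only at short distances. Conditioning on the
field plus white noise increases the mass, so that Radu's bounds apply to
the conditional measure. As in~\cite{BD}, it also preserves the
ferromagnetic structure. Alternately adding noise and resampling the
field gives the Markov chain known as the proximal
sampler~\cite{LST,CCSW}. We realize it by monotone Lipschitz maps, using
Eldan's stochastic localization~\cite{Eldan,EM}. Periodicity of the
cosine makes these maps contract large differences.

We then consider the mean field $u(r)$ produced at the origin by an
external field acting beyond distance $r$. The relative entropy this
field creates in a slightly smaller square is a boundary term, of order
$ru(r)$. Together with the sub-Gaussian bound this gives $u(r)=O(1/r)$.
Summability of the two-point function makes $ru(r)$ small at some bounded
scale, which in two dimensions is just enough to start an iteration.
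That iteration, and the passage from space to time, adapt the recursions
of Martinelli and Olivieri for attractive systems~\cite{MO}. The
qualitative principle that Gaussian concentration excludes phase
coexistence is due to Chazottes, Moles, Redig and Ugalde~\cite{CMRU}.

These are estimates of weak mixing type. They give no control under
arbitrary boundary conditions, so the classical criteria based on strong
mixing do not apply; see~\cite{BGPZ} for a different approach to this
difficulty in the Potts model. We show instead that, after many steps,
the chain retains information about its starting point only near a sparse
random set. The picture comes from Lubetzky and Sly~\cite{LS}, and the
comparison with an erasure channel from Polyanskiy and Wu~\cite{PW}.
Regions where the initial field is large are handled with
Cordero-Erausquin's transport identity~\cite{CE}. The outcome bounds the
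constant in Talagrand's inequality by a multiple of its own square root.
For a related passage from Wasserstein estimates to logarithmic Sobolev
inequalities, see~\cite{Wang}.

The Gaussian domination which we use for $z\le0$ goes back to Fr\"ohlich
and Park~\cite{FP}. For exponential decay of correlations at small
coupling and $\beta<4\pi$, see~\cite{FS,Barashkov}. From~\cite{Radu} we
take the bounds~\eqref{eq:radu-finite} and~\eqref{eq:radu-hessian}, and
the small-coupling theorem, which gives $g_c>0$.

Section~\ref{sec:reduction} reduces the results to an entropy estimate for
the chain. That estimate is proved in Section~\ref{sec:chain}.
Appendix~\ref{app:cov} contains the short-distance input.

\section{Reduction to an entropy estimate for a Markov chain}
\label{sec:reduction}

From now on, $c,C$ and all other unspecified constants depend only on
$\beta,m,z,\bar\chi$. We write $H(\cdot\,|\,\cdot)$ for relative entropy
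and $\W$ for the quadratic Wasserstein distance associated with
$\|\cdot\|$. A measure $\pi$ satisfies $\mathrm{LSI}(C)$ if
$\Ent_\pi f\le C\E_\pi\|\nabla\sqrt f\|^2$. By Otto and
Villani~\cite{OV}, this implies Talagrand's inequality
$\W(\cdot,\pi)^2\le CH(\cdot\,|\,\pi)$. A white noise of variance $s$ is
a centred Gaussian field $\xi$ with $\Var\langle f,\xi\rangle=s\|f\|^2$.

Let $\kappa$ be the large constant of Lemma~\ref{lem:covariance}. Take
$\varphi\sim\nu$ and an independent white noise $\xi$ of variance
$1/\kappa$, and denote by $\mu$ the law of $Y=\varphi+\xi$. Given $Y=y$,
the law of $\varphi$ is
\[
 \nu_y(d\varphi)\propto
 e^{\kappa\langle y,\varphi\rangle-\frac\kappa2\|\varphi\|^2}\nu(d\varphi).
\]
Let $P(y,\cdot)$ be the law of $\varphi+\xi$ when $\varphi\sim\nu_y$ and
$\xi$ is a fresh noise. This Markov kernel is reversible for $\mu$. Both
$\mu$ and $P$ are invariant under translations of $\Lambda$ and under
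$y\mapsto-y$. Call a probability measure $\rho=f\mu$ admissible if $f$ is
smooth, has bounded gradient and lies between two positive constants.

\begin{proposition}\label{prop:chain}
Let $\eps\le1\le L$. For every $y$, the measures $\nu_y$ and $P(y,\cdot)$
satisfy $\mathrm{LSI}(C)$, and $\|\nabla Pf\|\le CP\|\nabla f\|$. If
$\chi_{\eps,L}\le\bar\chi$, then for all admissible $\rho$ and $n\ge1$,
\begin{equation}\label{eq:entropy-estimate}
 H(\rho P^n\,|\,\mu)\le Cn^{-2}\bigl(\W(\rho,\mu)^2+H(\rho\,|\,\mu)\bigr).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming
Proposition~\ref{prop:chain}]
We begin with (ii). The substitution
\begin{equation}\label{eq:scaling}
 (\eps,L,m,z)\longmapsto(\eps/s,L/s,sm,s^\alpha z)
\end{equation}
leaves the lattice measure unchanged and multiplies $\gamma$ and $1/\chi$
by $s^2$. Since $\alpha<2$, we may assume $m^2\ge4\beta|z|$. For
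$\eps\ge1$ we then have $A+\Hess V_0\ge m^2/2$, and the Bakry--\'Emery
criterion applies. For $L\le1$ we use the bound
from~\cite[Section~2]{Radu},
\begin{equation}\label{eq:radu-finite}
 \gamma_{\eps,L}\ge m^2
 \exp\bigl[-C_\beta|z|(r^\alpha+L^2r^{\alpha-2})\bigr]
 \quad\text{if }r\le c_\beta\min\{m^{-1},L\},\ |z|r^\alpha\le c_\beta,
\end{equation}
with $r=cL$. It remains to treat $\eps\le1\le L$.

Let $\rho=f\mu$ be admissible and put $H_k=H(\rho P^k|\mu)$. The measure
$\rho P=(Pf)\mu$ is admissible too, and
\begin{equation}\label{eq:entropy-drop}
 H_0-H_1=\int\Ent_{P(y,\cdot)}f\,\mu(dy).
\end{equation}
If $y\sim\rho P$, then a sample from $fP(y,\cdot)/Pf(y)$ has law $\rho$,
while a sample from $P(y,\cdot)$ has law $\rho P^2$. Talagrand's
inequality for $P(y,\cdot)$ therefore gives
$\W(\rho,\rho P^2)^2\le C(H_0-H_1)$. By the triangle and Cauchy--Schwarz
inequalities, $\W(\rho,\rho P^n)^2\le CnH_0$ for even $n$.

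Let $\tau$ be the best constant in $\W(\rho,\mu)^2\le\tau H(\rho|\mu)$
over admissible $\rho$. It is finite, because at fixed $\eps,L$ the
measure $\mu$ is a bounded perturbation of a Gaussian.
By~\eqref{eq:entropy-estimate} there is an even $n\le C\sqrt{1+\tau}$
such that $H_n\le H_0/4$ for all admissible $\rho$. Hence
\[
 \W(\rho,\mu)\le\W(\rho,\rho P^n)+\sqrt{\tau H_n}
 \le\bigl(\sqrt{Cn}+\tfrac12\sqrt\tau\bigr)\sqrt{H_0}.
\]
It follows that $\tau\le4Cn\le C'\sqrt{1+\tau}$. Thus $\tau$ and $n$ are
bounded by constants. Summing~\eqref{eq:entropy-drop} over these $n$
steps and using the first part of the proposition gives
\[
 \tfrac34\Ent_\mu f\le C\sum_{k<n}\E_\mu\bigl\|\nabla\sqrt{P^kf}\bigr\|^2
 \le C\E_\mu\|\nabla\sqrt f\|^2 .
\]
To return to $\nu$, take $f(y)=\E_{\nu_y}F$. Then $\nabla f/(\kappa f)$ is
the difference between the means of $F\nu_y/f(y)$ and $\nu_y$.
Talagrand's inequality for $\nu_y$ yields
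$\|\nabla\sqrt f(y)\|^2\le C\Ent_{\nu_y}F$, and so
\[
 \Ent_\nu F=\E\Ent_{\nu_Y}F+\Ent_\mu f
 \le C\E\Ent_{\nu_Y}F\le C\mathbf D(\sqrt F).
\]

For (i), let $Z(s)$ be the mean of $e^{-V_0(\zeta+s)}$, where $s\in\R$ and
$\zeta$ is centred Gaussian with covariance $A^{-1}$. If $z\le0$, the
Fourier coefficients of the periodic function $e^{-V_0}$ are nonnegative.
The characteristic function of $\zeta$ is positive, so $Z(s)\le Z(0)$.
Completing the square, we find
\[
 \E_\nu e^{t\int\varphi}=e^{t^2L^2/(2m^2)}\frac{Z(t/m^2)}{Z(0)}
 \le e^{t^2L^2/(2m^2)}.
\]
Thus $\chi_{\eps,L}\le m^{-2}$, and (ii) applies.

For (iii), note that by~\eqref{eq:scaling} the finiteness of
$\sup_{\eps,L}\chi_{\eps,L}$ depends only on $\beta$ and
$g=zm^{-\alpha}$. The measure is ferromagnetic with an even single-site
weight. By the second Griffiths inequality, $\E_\nu\cosh(t\int\varphi)$
is therefore nonincreasing in $m$. Finiteness at some $g>0$ thus implies
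finiteness on $(0,g)$. With (i) and (ii), this defines $g_c$. It is
positive because \cite[Theorem~1.1]{Radu} gives~\eqref{eq:uniform} for
$|g|\le c_\beta$.

Finally let $\beta\le7\pi$, and fix $\eps$ and $m$. We can choose $T>0$
with $\frac12\log(1+\sqrt2)<T^2<\pi^2/\beta$. The measure $\nu$ has
nearest-neighbour coupling one and single-site law
\[
 \lambda(ds)\propto
 \exp\bigl[-(2+\tfrac12\eps^2m^2)s^2-2z\eps^\alpha\cos(\sqrt\beta s)\bigr]ds.
\]
As $z\to\infty$, this converges to a law supported on the odd multiples
of $\pi/\sqrt\beta$ and charging each of them. For large $z$ we thus have
$\lambda(|s|\ge\sqrt2T)\ge\lambda(|s|<T)$, whence
$\int(s^2-T^2)^k\lambda(ds)\ge0$ for all $k\in\N$. Under this condition,
Wells' inequality~\cite{MSW} states that $\E_\nu\varphi_x\varphi_{x'}$ is
at least its value for spins $\pm T$. These form an Ising model with
coupling $T^2$, which is in its ordered phase. Consequently
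$\chi_{\eps,L}\ge\int\E_\nu\varphi_0\varphi_x\,dx\to\infty$ as
$L\to\infty$, and~\eqref{eq:uniform} fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Let $\gamma$ be the infimum in~\eqref{eq:uniform}, $\mathcal L$ the
Langevin generator, and $\mathcal A=-\mathcal L+A+\Hess V_0$, acting on
$L^2(\nu;\R^\Lambda)$. Then $\mathcal A\nabla=-\nabla\mathcal L$. The
semigroup $e^{-t\mathcal A}$ preserves positivity, because $\Hess V_0$ is
diagonal and $A$ is nonpositive off the diagonal. As
$\one=\nabla\int\varphi$ and $\mathcal L$ has spectral gap at least
$\gamma$, every vector field with $|X|\le\one$ satisfies
\[
 \E_\nu\langle X,e^{-t\mathcal A}X\rangle
 \le\E_\nu\langle\one,e^{-t\mathcal A}\one\rangle\le L^2e^{-\gamma t}.
\]
By the spectral theorem, $\mathcal A\ge\gamma$. Let $\omega$ be
multiplication by $e^{cd}$, where $d$ is the distance to the sites on
which $G$ depends. For small $c$, the symmetric part of
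$\omega\mathcal A\omega^{-1}$ is at least
$\gamma-4\eps^{-2}(\cosh c\eps-1)\ge\gamma/2$. Hence
$\omega\mathcal A^{-1}\omega^{-1}$ has norm at most $2/\gamma$. The claim
follows from the Helffer--Sj\"ostrand formula~\cite{HS},
$\Cov_\nu(F,G)=\E_\nu\langle\nabla F,\mathcal A^{-1}\nabla G\rangle$.
\end{proof}

\section{Estimates for the Markov chain}\label{sec:chain}

Throughout this section $\eps\le1\le L$. We write $|x-x'|$ for the
periodic supremum distance, $d(x,B)$ for the distance to a set, $B_r(x)$
for the closed ball, and $B_r=B_r(0)$. Inequalities and absolute values
of fields and matrices are now understood entry by entry.

A \emph{kernel} is a symmetric, translation-invariant matrix $K\ge0$.
Kernels commute with each other. Put $k_x=\eps^{-2}K_{x\,\cdot}$, so that
$(Kv)_x=\langle k_x,v\rangle$. With $a_0$ as in
Lemma~\ref{lem:covariance}, we call $K$ \emph{regular} if
\begin{equation}\label{eq:regular}
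 \|e^{a_0|\cdot|}k_0\|_1+\|e^{a_0|\cdot|}k_0\|\le C.
\end{equation}
Let $\mean_t(h)$ be the mean of the measure proportional to
$e^{\langle h,\varphi\rangle-t\|\varphi\|^2/2}\nu(d\varphi)$.
Lemma~\ref{lem:covariance} bounds its Jacobian matrix by a regular kernel:
\begin{equation}\label{eq:cov-bound}
 0\le D\mean_t(h)\le K_t,\qquad
 \|K_t\|_\op\le t^{-1}(1+Ct^{-\alpha/2})\qquad(t\ge\kappa,\ h\in\R^\Lambda).
\end{equation}
We abbreviate the mean of $\nu_y$ by $\mean(y)=\mean_\kappa(\kappa y)$.
The density of $\mu$ satisfies
\begin{equation}\label{eq:score}
 \nabla\log\mu(y)=\kappa(\mean(y)-y).
\end{equation}

\subsection{A monotone representation}
Let $(W_t)_{t\ge\kappa}$ be a standard Brownian motion for
$\langle\cdot,\cdot\rangle$ with $W_\kappa=0$, and solve
\[
 dh_t=\mean_t(h_t)\,dt+dW_t,\qquad h_\kappa=\kappa y.
\]
This is the stochastic localization process. It has the same law as
$\kappa y+(t-\kappa)\varphi+W_t$ with $\varphi\sim\nu_y$ independent of
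$W$, and $\mean_t(h_t)$ is a martingale~\cite{EM}. Put
\[
 \Psi(y)=\frac{h_{3\kappa}-h_\kappa}{2\kappa}
 =\frac{W_{3\kappa}}{2\kappa}
  +\frac1{2\kappa}\int_\kappa^{3\kappa}\mean_t(h_t)\,dt,
 \qquad \Theta(y)=\Psi(y)+\eta,
\]
where $\eta$ is an independent white noise of variance $1/(2\kappa)$.
Then $\Theta(y)$ has law $P(y,\cdot)$. We take independent copies
$\Theta_i=\Psi_i+\eta_i$ of this random map and write
$\Theta^n=\Theta_n\circ\dots\circ\Theta_1$. Random initial fields are
always independent of the maps.

\begin{lemma}\label{lem:map}
There are a regular kernel $K$ and constants $a\in(0,a_0/4]$,
$\vartheta\in(0,1)$ and $M_0$ with the following properties. Call a field
$b\ge0$ slowly varying if $b_x\le e^{2a|x-x'|}b_{x'}$ for all $x,x'$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $0\le D\Psi\le K$ and $0\le D\mean\le K$.
\item If $b$ is slowly varying and $y'-y\le M_0+b$, then
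$\Psi(y')-\Psi(y)\le M_0+\vartheta b$.
\item $\Psi(y)=W_{3\kappa}/(2\kappa)+\mean(y)+\mathsf r(y)$, with
$\E\,\mathsf r_x(y)^2\le C$ for all $x,y$.
\item The measures $P(y,\cdot)$ and $\nu_y$ satisfy $\mathrm{LSI}(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:cov-bound}, the Jacobian of $y\mapsto h_t$ lies between $0$
and $\kappa\exp\int_\kappa^tK_s\,ds$. This gives (a) with
$K=\frac12Ie^I$, $I=\int_\kappa^{3\kappa}K_t\,dt$, since
$\mean(y)=\E\Psi(y)$. The kernel $K$ is regular by Young's inequality.

Let $p=2\pi/\sqrt\beta$ and $\vartheta_0=\kappa/(\kappa+m^2)$. Periodicity
of $V_0$ gives $\mean_t(h+(m^2+t)p)=\mean_t(h)+p$. Thus $h_t+(m^2+t)p$
solves the same equation as $h_t$, and $\Psi(y+p/\vartheta_0)=\Psi(y)+p$.
By monotonicity, $\Psi(y+s)\le\Psi(y)+\vartheta_0s+p$ for every constant
$s\ge0$. For slowly varying $b$, write $b\le b_x+(b-b_x)_+$ to obtain
\[
 \Psi_x(y+b)-\Psi_x(y)\le p+b_x\Bigl(\vartheta_0
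   +\sum_{x'}K_{xx'}(e^{2a|x-x'|}-1)\Bigr)\le p+(\vartheta_0+Ca)b_x .
\]
Choose $a$ so that $\vartheta=\vartheta_0+Ca<1$, and set
$M_0=p/(1-\vartheta)$. Applying the bound to $M_0+b$ proves (b).

The martingale $\mean_t(h_t)$ starts at $\mean(y)$ and has differential
$D\mean_t(h_t)\,dW_t$. By~\eqref{eq:regular}, each coordinate has bounded
quadratic variation on $[\kappa,3\kappa]$, which gives (c).

For (d) we argue as for the Brownian transport map~\cite{MS}. By
Gr\"onwall's inequality and~\eqref{eq:cov-bound}, adding
$\int_\kappa^\cdot g_s\,ds$ to $W$ moves $h_T$ by at most
\[
 C\int_\kappa^T\frac Ts\|g_s\|\,ds
 \le CT\Bigl(\int_\kappa^T\|g_s\|^2ds\Bigr)^{1/2}.
\]
The Gaussian logarithmic Sobolev inequality thus passes to $\Theta(y)$,
and to $h_T/T$ uniformly in $T$. The law of $h_T/T$ converges to $\nu_y$
as $T\to\infty$.
\end{proof}

We shall use two local norms,
\[
 \|v\|_x=\|e^{-a|\cdot-x|}v\|,\qquad [v]_x=\|e^{-2a|\cdot-x|}v\|\le\|v\|_x .
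\]
The field $[v]$ is slowly varying, and $K|v|\le C[v]$
by~\eqref{eq:regular}. Summing the exponential weights gives
$\|[v]\|\le C\|v\|$ and $\|[v]\|_x\le C\|v\|_x$, and also $Kb\le Cb$ for
slowly varying $b$. In particular, $\Theta$ and $\mean$ are $C$-Lipschitz
for $\|\cdot\|$ and for each $\|\cdot\|_x$. Using (a) in the first step,
and (a) or (b) in the others, we get for $n\ge1$
\begin{equation}\label{eq:two-bounds}
 |\Theta^n(y+v)-\Theta^n(y)|\le
 \min\bigl\{M_0+C\vartheta^n[v],\ C^n[v]\bigr\}.
\end{equation}
This holds for all values of the additive noises $\eta_i$.

\subsection{Conditional measures}
Let $\mu_h$ be the probability measure proportional to
$e^{\kappa\langle h,y\rangle}\mu(dy)$. For $B\subset\Lambda$, let
$\mu_{B,h}^y$ be its conditional law given $Y=y$ on $B^c$, and write
$\mu_B^y=\mu_{B,0}^y$. By~\eqref{eq:score} and Lemma~\ref{lem:map}(a),
their log-densities have nonnegative mixed derivatives. They therefore
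satisfy the FKG inequality and increase stochastically with $h$ and $y$.

Tilting the joint law of $(\varphi,Y)$ by $e^{\kappa\langle h,Y\rangle}$
preserves the law of $\varphi$ given $Y$, and shifts the law of $Y$ given
$\varphi$ by $h$. Hence $\mu_{B,h}^y$ is invariant for the chain
\begin{equation}\label{eq:forced-chain}
 X\longmapsto(\Theta(X)+h)\one_B+y\one_{B^c}.
\end{equation}
This chain has a positive transition density on $\R^B$, so it converges
in law from every starting point. Run two such chains with the same maps
and take a subsequential limit of their joint law. Any closed constraint
on their difference which is preserved by the iteration then holds for
some coupling of their invariant measures.

\begin{lemma}\label{lem:conditional}
The following bounds are uniform in $B$ and $y$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $0\le h\le b$ with $b$ slowly varying, one can couple $Y\sim\mu$
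and $Y^h\sim\mu_h$ so that $h\le Y^h-Y\le M_0+b/(1-\vartheta)$.
\item If $0\le\nabla f\le k$ on $B$, for a fixed field $k\ge0$ supported
in $B$, then $\Var_{\mu_B^y}f\le C(\|k\|_1+\|k\|)^2$.
\item If $w\ge0$ is supported in $B$ and
$G(y)=\E_{\mu_B^y}\langle w,Y\rangle$, then for $x\notin B$,
\[
 0\le\nabla_xG\le C(\|w\|_1+\|w\|)e^{-a_0d(x,B)}.
\]
\item If $M\ge M_0$ and $0\le y'-y\le M$ on $B^c$, then
\[
 H(\mu_B^{y'}\,|\,\mu_B^y)\le CM\int_{B^c}e^{-a_0d(x,B)}(y'_x-y_x)\,dx,
\]
where both measures are regarded as laws on $\R^B$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:map}(a) and (b), the constraint in (a) is preserved
by~\eqref{eq:forced-chain} with $B=\Lambda$.

For (b), normalize $\|k\|_1+\|k\|=1$, so that $Kk\le C$. Compare the
chains with $h=\pm k$ and $h=0$. If their difference is at most
$k+M_0+s$ in absolute value, then after one step it is at most
$k+Kk+M_0+\vartheta s$. The bound is preserved for a large constant $s$.
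The means of $\langle k,Y\rangle$ under $\mu^y_{B,\pm k}$ and $\mu_B^y$
thus differ by at most $C$. By convexity of the logarithmic moment
generating function,
$\E_{\mu_B^y}e^{\pm\kappa\langle k,Y-\E_{\mu_B^y}Y\rangle}\le C$, so
$\langle k,Y\rangle$ has bounded variance. Both $f$ and
$\langle k,Y\rangle-f$ are increasing, and FKG gives
$\Var f\le\Var\langle k,Y\rangle$.

By~\eqref{eq:score},
$\nabla_xG=\kappa\Cov_{\mu_B^y}(\langle w,Y\rangle,\mean_x)\ge0$. Now (c)
follows from Cauchy--Schwarz and (b), with $k=w$ and $k=k_x\one_B$.

For (d), the constraint $0\le X'-X\le M$ is preserved, so it holds for a
coupling of $\mu_B^y$ and $\mu_B^{y'}$. The function
$\ell=\log(d\mu_B^{y'}/d\mu_B^y)$ satisfies
$0\le\nabla\ell\le\kappa K(\one_{B^c}(y'-y))$. Since $\E\ell(X)\le0$,
\[
 H(\mu_B^{y'}|\mu_B^y)\le\E[\ell(X')-\ell(X)]
 \le\kappa M\langle K\one_B,\one_{B^c}(y'-y)\rangle .
\]
Finally, $(K\one_B)_x\le Ce^{-a_0d(x,B)}$.
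\end{proof}

\subsection{Decay in space}
Assume from now on that $\chi_{\eps,L}\le\bar\chi$. For $r\ge1$ put
\[
 h_r=(M_0+1)\one_{B_r^c},\qquad u(r)=\E_{\mu_{h_r}}Y_0 .
\]
The function $u$ is nonincreasing, $0\le u\le C$, and $u(r)=0$ for
$r\ge L/2$. Translation invariance and monotonicity in $h$ give
\begin{equation}\label{eq:sandwich}
 u(r+|x|)\le\E_{\mu_{h_r}}Y_x\le u(r-|x|)\qquad(|x|\le r-1).
\end{equation}
Let $F_x$ be the average of $Y$ over $B_1(x)$. For $1\le r<L/18$ and
$x\in B_r$, let $G_x=\E_\mu[F_x\,|\,Y|_{B_{4r}^c}]$. We first show that
$u$ controls the fluctuations of $G_x$.

\begin{lemma}\label{lem:fluctuation}
For such $r$ and $x$, $(\E_\mu G_x^2)^{1/2}\le u(r)+Ce^{-ar/2}$.
\end{lemma}

\begin{proof}
Let $\theta>0$. By Lemma~\ref{lem:conditional}(c), the function
$\theta G_x-\kappa\langle h,\cdot\rangle$ is decreasing for
$h=C\theta\one_{B_{4r}^c}$. By FKG, the measure proportional to
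$e^{\theta G_x}\mu$ is dominated by $\mu_h$. Under that measure, $G_x$ and
$F_x$ have the same mean. Thus
\[
 \frac d{d\theta}\log\E_\mu e^{\theta G_x}\le\E_{\mu_h}F_x=\E G'(Y^h),
\]
where $G'(y)=\E_{\mu_{B'}^y}F_x$ and $B'=B_{r+1}(x)$, a set on which $h$
vanishes. Apply Lemma~\ref{lem:conditional}(a) with
$b=C\theta e^{-2ad(\cdot,B_{4r}^c)}$, and then (c) to $G'$. Since $B'$ is
at distance at least $r$ from $B_{4r}^c$,
\[
 \E G'(Y^h)\le\E G'(Y+M_0)+C\theta r^2e^{-2ar}.
\]
By (a) with $h'=(M_0+1)\one_{\Lambda\setminus B'}$ and
by~\eqref{eq:sandwich}, $\E G'(Y+M_0)\le\E_{\mu_{h'}}F_x\le u(r)$. It
follows that
$\log\E_\mu e^{\theta G_x}\le\theta u(r)+C\theta^2e^{-ar}$ for all
$\theta>0$. Chernoff's bound and the symmetry of $G_x$ finish the proof.
\end{proof}

\begin{proposition}\label{prop:space}
For all $r\ge1$, $u(r)\le Cr^{-5}$.
\end{proposition}

\begin{proof}
Put $U(r)=ru(r)$. For $1\le r<L/18$, let $\bar F$ be the average of $F_x$
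over $x\in B_r$, and set
\[
 Z=r\,\E_\mu[\bar F\,|\,Y|_{B_{4r}^c}],\qquad \sigma(r)^2=\E_\mu Z^2 .
\]
For $r\ge L/18$ put $\sigma(r)=0$. We claim that, for all $r\ge1$,
\begin{equation}\label{eq:space-recursion}
 U(9r)\le9^{-6}U(r)+C\sigma(r)^{3/2}+Ce^{-ar}.
\end{equation}
The left side vanishes unless $r<L/18$, so we assume this.

We have $\bar F=\langle w,Y\rangle$ with
$0\le w\le C_0r^{-2}\one_{B_{2r}}$. There are $N\ge cL^2/r^2$ translates
$w_1,\dots,w_N$ of $w$ with disjoint supports, and
$C_0r^{-2}-\sum_iw_i\ge0$. For $t>0$, the FKG and Jensen inequalities and
\eqref{eq:chi} give
\[
 N\log\E_\mu e^{t\bar F}\le\log\E_\mu e^{tC_0r^{-2}\int Y}
 \le\tfrac12(\bar\chi+\kappa^{-1})t^2C_0^2r^{-4}L^2 .
\]
By symmetry and conditional Jensen,
\begin{equation}\label{eq:subgaussian}
 \E_\mu e^{\theta Z}\le e^{C\theta^2}\qquad(\theta\in\R).
\end{equation}

Take $h=h_{7r}$ and $B=B_{5r}$. Couple $Y\sim\mu$ and $Y^h\sim\mu_h$ with
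$0\le Y^h-Y\le C$. Given this pair, sample $X\in\R^B$ from
$\mu_B^{Y^h}$. Since $h=0$ on $B$, the field equal to $X$ on $B$ and to
$Y^h$ outside has law $\mu_h$. Let $\lambda$ be the law of the field equal
to $X$ on $B$ and to $Y$ outside. By Lemma~\ref{lem:conditional}(c), the
values of $Z$ at these two fields differ by at most $Ce^{-ar}$.
With~\eqref{eq:sandwich}, this gives
\[
 ru(9r)\le r\E_{\mu_h}\bar F=\E_{\mu_h}Z\le\E_\lambda Z+Ce^{-ar}.
\]
The measures $\lambda$ and $\mu$ have the same marginal on $B^c$. Also,
$\E(Y^h_x-Y_x)\le u(r)$ for $x\in B_{6r}$. Convexity of relative entropy
and Lemma~\ref{lem:conditional}(d) yield
\[
 H(\lambda|\mu)\le\E H(\mu_B^{Y^h}|\mu_B^Y)
 \le C\int_{B^c}e^{-a_0d(x,B)}\E(Y_x^h-Y_x)\,dx
 \le C_1U(r)+Ce^{-ar}.
\]
The dimension enters here: the perimeter of $B$ has the same order as the
factor $r$ which normalizes $Z$. Since $\E_\mu Z=0$, the entropy
inequality gives
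\[
 \theta\E_\lambda Z\le H(\lambda|\mu)+\log\E_\mu e^{\theta Z}
 \le H(\lambda|\mu)+\theta^2\E_\mu[Z^2e^{\theta|Z|}].
\]
Fix $\theta=9^7C_1$. By H\"older's inequality and~\eqref{eq:subgaussian},
the last expectation is at most
$\sigma(r)^{3/2}(\E_\mu Z^2e^{4\theta|Z|})^{1/4}\le C\sigma(r)^{3/2}$.
This proves~\eqref{eq:space-recursion}.

We now use three bounds on $\sigma$. First, $\sigma\le C$
by~\eqref{eq:subgaussian}. As $U\le C$ on $[1,9]$, the recursion shows
that $U\le C$ everywhere.

Second, let $S(x)=\Cov_\mu(F_0,F_x)$. Then $S\ge0$ and
$\int S=L^{-2}\Var_\mu(\int Y)\le C$. Conditional FKG gives
$\Cov_\mu(G_x,G_{x'})\le S(x-x')$. By Lemma~\ref{lem:fluctuation} and
$U\le C$, this covariance is also at most $Cr^{-2}$. Therefore
\[
 \sigma(r)^2\le C\int_{|x|\le2r}\min\{S(x),r^{-2}\}\,dx
 \le\frac Cr+C\int_{\sqrt r<|x|\le2r}S(x)\,dx .
\]
Given integers $k,N$ and $r_0\ge2\cdot9^k$, put $r_i=r_0^{4^i}$. The annuli
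$\sqrt{r_i}<|x|\le r_i^2$ are disjoint, so for some $i<N$ the integral of
$S$ over the annulus is at most $C/N$. For this $i$ we have
$\sigma(9^jr_i)^2\le C/r_0+C/N$ for all $j\le k$, and
\[
 U(9^kr_i)\le C9^{-6k}+C(r_0^{-1}+N^{-1})^{3/4}.
\]
Thus, for any $\delta>0$ and $r_*$, there is $r\ge r_*$ with
$U(r)\le\delta$, and $r$ is bounded in terms of $\delta$, $r_*$ and the
constants.

Third, Lemma~\ref{lem:fluctuation} gives
$\sigma(r)\le U(r)+Cre^{-ar/2}$, whence
\[
 U(9r)\le\bigl(9^{-6}+CU(r)^{1/2}\bigr)U(r)+Ce^{-ar/2}.
\]
Choose $\delta$ small and then $r_*$ large. Starting from the scale $r$
just found, induction gives $U(9^jr)\le\delta9^{-4j}$ for all $j\ge0$.
The proposition follows because $u$ is nonincreasing.
\end{proof}

\subsection{Decay in time}
A typical sample of $\mu$ is as rough as white noise. We therefore
measure the size of a starting point through its conditional mean,
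\[
 \Phi_x(y)=1+\|\mean(y)\|_x .
\]
This function is $C$-Lipschitz for $\|\cdot\|_x$. By symmetry and
Lemma~\ref{lem:conditional}(b) with $B=\Lambda$, we have
$\E_\mu\mean_x^2\le C$. Hence $\E_\mu\Phi_x\le C$.

\begin{proposition}\label{prop:time}
There is a constant $n_0$ such that, for all $x$ and $y$,
\begin{align}
 P^n\Phi_x(y)&\le C+C\vartheta^n\Phi_x(y)&&(n\ge2),\label{eq:lyapunov}\\
 |\E\,\Theta^n_x(y)|&\le Ce^{-n^c}\Phi_x(y)&&(n\ge n_0).\label{eq:time-decay}
\end{align}
\end{proposition}

\begin{proof}
Let $Y\sim\mu$, $Y_n=\Theta^n(Y)$ and $X_n=\Theta^n(y)$. The white noises
cancel in $v=X_1-Y_1$, and Lemma~\ref{lem:map}(c) gives
$\E\|v\|_x\le C\Phi_x(y)$. By~\eqref{eq:two-bounds},
\begin{equation}\label{eq:coming-down}
 |X_j-Y_j|\le M_0+C\vartheta^j[v]\qquad(j\ge2).
\end{equation}
Since $\Phi_x$ is Lipschitz and $Y_j\sim\mu$, this
proves~\eqref{eq:lyapunov}.

Put $\Gamma_n(y)=\E\,\Theta^n_0(y)$ and $\delta(n)=\E\,\Gamma_n(Y+M_0)$. As
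$\Theta(Y)\le\Theta(Y+M_0)\le\Theta(Y)+M_0$, the sequence $\delta$ is
nonnegative and nonincreasing. Apply $n$ more maps
to~\eqref{eq:coming-down} and use the sign symmetry for the lower bound.
This gives
$|\Gamma_{j+n}(y)|\le\delta(n)+C^{n+1}\vartheta^j\Phi_0(y)$. For a large
integer constant $N$, we conclude that
\begin{equation}\label{eq:worst-case}
 |\Gamma_k(y)|\le\delta(n)+e^{-n}\Phi_0(y)\qquad(k\ge Nn,\ n\ge1).
\end{equation}
It remains to prove $\delta(n)\le Ce^{-n^c}$.

We first show that $\delta(n)\to0$ uniformly in $\eps,L$. Fix $r\ge1$.
There is a coupling of two white noises $\eta,\eta'$ of variance
$1/(2\kappa)$ for which $\eta-\eta'=\zeta\one_{B_r}$, with
\[
 \zeta\le1-\vartheta,\qquad \mathbb P(\zeta\le-M_0-1)\ge q_r>0,
\]
and $q_r$ is independent of $\eps,L$. Indeed, only the averages over $B_r$
need to be coupled. These are real Gaussians with variance between
$cr^{-2}$ and $C$. Let them agree outside $[-M_0-1,M_0+1]$. Inside this
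interval, obtain the second from the first by a small downward cyclic
shift of the quantiles, which sends the lowest piece to the top.

Run the chain $X$ from $Y+M_0$, and run the stationary
chain~\eqref{eq:forced-chain} with $B=\Lambda$, $h=h_r$ from
$X'_0=Y^{h_r}\ge Y$. Use the same maps $\Psi_i$ and the coupled noises. If
$X-X'\le M_0+1$, then after one step
\[
 X-X'\le M_0+\vartheta+\zeta\one_{B_r}-(M_0+1)\one_{B_r^c}.
\]
The right side is at most $M_0+1$, and with probability at least $q_r$ it
is nonpositive everywhere. Once this happens, use equal noises, so that
$X\le X'$ persists. Hence
$\delta(n)\le u(r)+(M_0+1)(1-q_r)^n$, and Proposition~\ref{prop:space}
gives the uniform convergence.

To obtain a rate, let $k=Nn$ and $D=\Theta^n(Y+M_0)-Y_n$. Then
$0\le D\le M_0$, $\E D_x=\delta(n)$, and
$\delta(n+k+1)=\E\,\Gamma_{k+1}(Y_n+D)$. Put $D'=D\one_{B_r^c}\le h_r$. By
Lemma~\ref{lem:conditional}(a) and comparison with the forced chain,
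\[
 \E\,\Gamma_{k+1}(Y_n+D')\le\E\,\Gamma_{k+1}(Y^{h_r})\le u(r).
\]
Given $\Psi$, one step of the chain is Gaussian. So the total variation
distance between $P(y+D,\cdot)$ and $P(y+D',\cdot)$ is at most
$C\|D\one_{B_r}\|$, whose mean is at most $Cr\delta(n)^{1/2}$. Write
$\Gamma_{k+1}=P\Gamma_k$ and use~\eqref{eq:worst-case} to get
\[
 \E\bigl[\Gamma_{k+1}(Y_n+D)-\Gamma_{k+1}(Y_n+D')\bigr]
 \le Cr\delta(n)^{3/2}+Ce^{-n}.
\]
We have proved that, for all $n,r\ge1$,
\[
 \delta((N+2)n)\le Cr\delta(n)^{3/2}+Cr^{-5}+Ce^{-n}.
\]
Suppose that $\delta(n)\le s$ and $e^{-n}\le s^2$, with $s$ sufficiently
small. The choice $r=s^{-1/4}$ gives
$\delta((N+2)n)\le Cs^{5/4}\le s^{9/8}$. Both assumptions then hold for
the pair $((N+2)n,s^{9/8})$. The uniform convergence starts this
induction at a bounded $n$, and $\delta(n)\le Ce^{-n^c}$ follows.
\end{proof}

\subsection{Relative entropy between two starting points}
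Partition $\Lambda$ into rectangular cells $q$ with side lengths in
$[1,4)$. The next lemma says that a cell in which the signal is almost
deterministic can usually be left unobserved. It combines the
cell-by-cell comparison of~\cite{PW} with the contraction of entropy under
Gaussian convolution used in~\cite{CCSW}.

\begin{lemma}\label{lem:erasure}
Let a random field $X$ have two laws $\mathsf P,\mathsf Q$ of bounded
support, and let $0<3\kappa s^2\le1$. Suppose that some cells are declared
good, and that for each good $q$ the $\mathsf Q$-support of $X\one_q$ has
diameter at most $s$. For a union $S$ of cells, let $H_t(S)$ be the
relative entropy of the $\mathsf P$-law of $(X+\xi^t)\one_S$ with respect
to its $\mathsf Q$-law, where $\xi^t$ is an independent white noise of
variance $t$. Then
\[
 H_{1/(2\kappa)}(\Lambda)\le\E H_{s^2}(S).
\]
Here $S$ contains every cell which is not good, and each good cell
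independently with probability $p=3\kappa s^2$.
\end{lemma}

\begin{proof}
Consider first a single good cell. The covariance of any law on a set of
diameter $s$ has norm at most $s^2/4$. For $t\ge s^2$, the
$\mathsf Q$-law of $(X+\xi^t)\one_q$ is therefore strongly log-concave with
constant $\lambda_t=t^{-1}-s^2/(4t^2)$. The derivative of $H_t(q)$ is
minus one half of the relative Fisher information. By Bakry--\'Emery,
$\partial_tH_t(q)\le-\lambda_tH_t(q)$, and hence
\[
 H_{1/(2\kappa)}(q)\le2e^{1/4}\kappa s^2H_{s^2}(q)\le pH_{s^2}(q).
\]
Let $\mathcal O$ be any collection of noisy observations of other cells.
Conditioning on $\mathcal O$ does not enlarge the support, so this bound
also holds for the conditional laws. Write $H[\,\cdot\,]$ for the relative
entropy between the two laws of the indicated variables. The chain rule
gives
\[
 H\bigl[\mathcal O,(X+\xi^{1/(2\kappa)})\one_q\bigr]
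 \le(1-p)H[\mathcal O]+pH\bigl[\mathcal O,(X+\xi^{s^2})\one_q\bigr].
\]
For a cell which is not good, the same holds with $p=1$ by data
processing. Apply these inequalities to one cell after another.
\end{proof}

\begin{proposition}\label{prop:two-points}
There are constants $n_1,C_2$ such that, for $n\ge n_1$ and all $y,v$,
\[
 H\bigl(P^n(y+v,\cdot)\,|\,P^n(y,\cdot)\bigr)
 \le\frac C{n^2}\|v\|^2+\frac C{n^4}
 \iint_{|x-x'|\le C_2n}\Phi_{x'}(y)\min\{1,\|v\|_x^2\}\,dx\,dx'.
\]
\end{proposition}

\begin{proof}
Put $s=n^{-3}$ and $M=n^{10}$. Call a cell large if $\|v\one_q\|>M$.
Write $v=v'+v''$, where $v''$ is the restriction of $v$ to the large
cells. We shall absorb $v'$ into the first noise and let the dynamics
contract $v''$.

\emph{The two laws.}
Write $w=\Psi_1(y+v')-\Psi_1(y)=\sum_qa_qe_q$, with $a_q\ge0$ and $e_q$ a
unit vector supported in $q$. Since $|w|\le C[v']$,
\begin{equation}\label{eq:aq}
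 \sum_qa_q^2\le C\|v\|^2,\qquad
 a_q\le C_3\min\{M,\|v\|_x\}\quad(x\in q).
\end{equation}
Let $\eta^\perp$ be the component of $\eta_1$ orthogonal to all the $e_q$.
Condition on $\eta^\perp$, on $\eta_2,\dots,\eta_{n-1}$ and on all the
$\Psi_i$. By convexity, it is enough to bound the average of the
conditional relative entropies. For $\sigma=(\sigma_q)$ define
\[
 F(\sigma)=\Psi_n\circ\Theta_{n-1}\circ\dots\circ\Theta_2
 \Bigl(\Psi_1(y+v')-w+\eta^\perp+\sum_q\sigma_qe_q\Bigr),
\]
and define $\tilde F$ in the same way with $\Psi_1(y+v)$ in place of
$\Psi_1(y+v')$. Let the $\sigma_q$ be independent Gaussians of variance
$1/(2\kappa)$, with means $a_q$ under $\mathsf P$ and $0$ under
$\mathsf Q$. The chain from $y+v$ then ends at
$\tilde F(\sigma)+\eta_n$ with $\sigma\sim\mathsf P$. The chain from $y$
ends at $F(\sigma)+\eta_n$ with $\sigma\sim\mathsf Q$.

By~\eqref{eq:two-bounds},
$|\tilde F-F|\le C\vartheta^n[v'']+\min\{M_0,C^n[v'']\}$ for every
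$\sigma$. The squared norm of the last term is at most
\[
 \sum_{q\text{ large}}\int
 \min\bigl\{M_0^2,C^{2n}e^{-4ad(x,q)}\|v\one_q\|^2\bigr\}dx
 \le C\sum_{q\text{ large}}(n+\log\|v\one_q\|)^2
 \le\frac{Cn^2}M\|v\|^2 .
\]
Consequently,
\begin{equation}\label{eq:large-part}
 \|\tilde F(\sigma)-F(\sigma)\|^2\le Cn^{-8}\|v\|^2 .
\end{equation}

\emph{Revealing the large noises.}
Let $M'=8C_3M$ and $\bar\sigma_q=\sigma_q\one_{\{|\sigma_q|>M'\}}$. The
likelihood ratio $\ell_q=e^{2\kappa a_q\sigma_q-\kappa a_q^2}$ satisfies
$|\ell_q-1|\le Ca_q|\sigma_q|e^{\kappa\sigma_q^2/4}$ when
$|\sigma_q|>M'$. The $\chi^2$-divergence between the two laws of
$\bar\sigma_q$ is therefore at most
\[
 2\E_{\mathsf Q}\bigl[(\ell_q-1)^2;\,|\sigma_q|>M'\bigr]
 \le Ca_q^2e^{-\kappa M'^2/4}.
\]
So the relative entropy between the two laws of $\bar\sigma$ is at most
$Cn^{-2}\|v\|^2$. By the chain rule, we may pay this amount, condition on
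$\bar\sigma$, and average over its $\mathsf P$-law.

The coordinates with $\bar\sigma_q=0$ remain independent. Their laws
$\mathsf P_q^*,\mathsf Q_q^*$ are the two Gaussians conditioned on
$[-M',M']$. This interval has $\mathsf P$-probability at least $1/2$, and
$\mathsf Q_q^*$ is strongly log-concave. The chain rule and Talagrand's
inequality give
\begin{equation}\label{eq:truncated}
 H(\mathsf P_q^*|\mathsf Q_q^*)\le2\kappa a_q^2,\qquad
 \W(\mathsf P_q^*,\mathsf Q_q^*)^2\le Ca_q^2 .
\end{equation}

\emph{The good cells.}
Put $\bar y=\Theta_2(\Psi_1(y)+\eta^\perp+\sum_q\bar\sigma_qe_q)$. If
$\bar\sigma$ is replaced by any compatible $\sigma$, the argument changes
by at most $M'$ in norm on each cell. The value then changes by at most
$CM$ at each site. By monotonicity,
\[
 F^-\le F(\sigma)\le F^+,\qquad
 F^\pm=\Psi_n\circ\Theta_{n-1}\circ\dots\circ\Theta_3(\bar y\pm CM).
\]
Declare $q$ good if $\|(F^+-F^-)\one_q\|\le s$, and bad otherwise. This
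depends only on the variables on which we have conditioned.

We next average over these variables to bound the probability of a bad
cell. Under $\mathsf P$, the field
$\eta^\perp+\sum_q(\sigma_q-a_q)e_q$ is a white noise of variance
$1/(2\kappa)$ independent of $\Psi_1$. It differs from
$\eta^\perp+\sum_q\bar\sigma_qe_q$ by at most $CM$ in norm on each cell.
By~\eqref{eq:lyapunov},
$\E\Phi_x(\bar y\pm CM)\le P^2\Phi_x(y)+CM\le CM\Phi_x(y)$. The last $n-2$
maps are independent of $\bar y$, and $F^+-F^-\le CM$ by
Lemma~\ref{lem:map}(b). Markov's inequality and~\eqref{eq:time-decay} give
\begin{equation}\label{eq:bad}
 \mathbb P(q\text{ is bad})
 \le\frac{CM}{s^2}\int_q\E(F^+_x-F^-_x)\,dx
 \le\frac{CM^2}{s^2}e^{-(n-2)^c}\int_q\Phi_x(y)\,dx .
\end{equation}

\emph{The observed cells.}
Apply Lemma~\ref{lem:erasure} to the conditional laws of
$\tilde F(\sigma)$ under $\mathsf P$ and of $F(\sigma)$ under $\mathsf Q$.
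Fix the resulting set $S$. Call a cell near if it is within distance
$R=C_4n$ of $S$, and far otherwise. Reveal the remaining near coordinates
of $\sigma$. By~\eqref{eq:truncated}, this costs at most
$2\kappa\sum_{q\text{ near}}a_q^2$.

Given those coordinates, couple each far coordinate optimally. We obtain
$\sigma,\sigma'$ with the two conditional laws, equal on the near cells,
and with $\E\sum_q(\sigma_q-\sigma'_q)^2\le C\|v\|^2$. If $C_4$ is large,
\eqref{eq:two-bounds} gives
\[
 \E\|(F(\sigma)-F(\sigma'))\one_S\|^2
 \le C^{2n}e^{-2aR}\|v\|^2\le n^{-8}\|v\|^2 .
\]
Use convexity, the formula for the relative entropy of two translates of
a Gaussian, and~\eqref{eq:large-part}. The result is
\[
 H_{s^2}(S)\le2\kappa\sum_{q\text{ near}}a_q^2
 +\frac1{2s^2}\E\|(\tilde F(\sigma)-F(\sigma'))\one_S\|^2
 \le2\kappa\sum_{q\text{ near}}a_q^2+\frac C{n^2}\|v\|^2 .
\]
It remains to average the sum. A given cell is within distance $R$ of a
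selected good cell with conditional probability at most $CR^2s^2$. These
cells contribute at most $Cn^{-4}\|v\|^2$. For cells within distance $R$
of a bad cell, use~\eqref{eq:bad}, a union bound, and the deterministic
estimate $a_q^2\le CM^2\min\{1,\|v\|_x^2\}$ from~\eqref{eq:aq}. Since
$M^4s^{-2}e^{-(n-2)^c}\le Cn^{-4}$, their contribution is bounded by the
second term in the statement, with $C_2=C_4+8$.
\end{proof}

\subsection{Completion of the estimates}
We shall integrate Proposition~\ref{prop:two-points} over an optimal
coupling of $\mu$ and $\rho$. Although $\Phi_x$ has bounded mean, the
displacement $v$ might be concentrated where $\Phi_x$ is large. The next
lemma shows that such concentration has an entropy cost.

Let $\rho$ be admissible. Both $\mu$ and $\rho$ have smooth positive
densities on $\R^\Lambda$. The Brenier map $y\mapsto y+v(y)$ from $\mu$ to
$\rho$ is therefore a smooth diffeomorphism~\cite{CF}. The matrix $Dv$ is
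symmetric, its eigenvalues satisfy $\lambda_i>-1$, and
$\E_\mu\|v\|^2=\W(\rho,\mu)^2$. Put
$\mathcal E=\W(\rho,\mu)^2+H(\rho|\mu)$.

\begin{lemma}\label{lem:hardy}
For every $e\in\Lambda$,
$\ \E_\mu\int\Phi_{x+e}\min\{1,\|v\|_x^2\}\,dx\le C\mathcal E$.
\end{lemma}

\begin{proof}
Let $\mathcal H=-\log\mu$. By~\eqref{eq:score}, its Hessian has norm at
most $C$. As in~\cite{CE}, the change of variables formula gives
\[
 H(\rho|\mu)=\E_\mu\bigl[\mathcal H(Y+v)-\mathcal H(Y)-\log\det(1+Dv)\bigr].
\]
Integration by parts gives
$\E_\mu\langle\nabla\mathcal H,v\rangle=\E_\mu\Tr Dv$. It is justified by
a cutoff, because $v,\nabla\mathcal H\in L^2(\mu)$ and $\Tr Dv$ is bounded
below. Hence
$\E_\mu\sum_i(\lambda_i-\log(1+\lambda_i))\le C\mathcal E$. Write
$Dv=A_1+A_2$, where $A_2$ is the spectral part with eigenvalues greater
than one. Then
\begin{equation}\label{eq:brenier}
 \E_\mu\bigl[\Tr A_1^2+\Tr A_2\bigr]\le C\mathcal E .
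\end{equation}

Next we prove that bounded $C^1$ functions $g\ge0$ with integrable
gradient satisfy
\begin{equation}\label{eq:hardy}
 \E_\mu[\Phi_xg]\le C\E_\mu\bigl[g+\|\nabla g\|_x\bigr].
\end{equation}
Let $f$ be $1$-Lipschitz for $\|\cdot\|_x$, and recall that
$Y=\varphi+\xi$. The definition of $P$ and the Gaussian covariance formula
give
\[
 \E_\mu[(f-Pf)g]=\E\Cov\bigl(f(Y),g(Y)\,|\,\varphi\bigr)
 =\frac1\kappa\int_0^1
  \E\langle\nabla f(\varphi+\xi_t),\nabla g(Y)\rangle\,dt
 \le\frac1\kappa\E_\mu\|\nabla g\|_x .
\]
Here $\xi_t=t\xi+\sqrt{1-t^2}\,\xi'$ with $\xi'$ an independent copy of
$\xi$. By~\eqref{eq:lyapunov}, $P^N\Phi_x\le C+\Phi_x/2$ for a constant
$N$. The functions $P^k\Phi_x$, $k<N$, are $C$-Lipschitz for
$\|\cdot\|_x$. Summing the last display over them
proves~\eqref{eq:hardy}.

Take $g_x=\|v\|_x^2/(1+\|v\|_x^2)\ge\frac12\min\{1,\|v\|_x^2\}$, and let
$\omega_x$ be multiplication by $e^{-a|\cdot-x|}$. Then
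$\nabla g_x=2(1+\|v\|_x^2)^{-2}Dv\,\omega_x^2v$. Since $A_2$ is positive
semidefinite,
\[
 \begin{aligned}
 \|\nabla g_x\|_{x+e}
 &\le\min\{2\|v\|_x,1\}\,\|\omega_{x+e}Dv\,\omega_x\|_\op\\
 &\le\|v\|_x^2+\Tr(A_1^2\omega_x^2)
     +\Tr\bigl(A_2(\omega_x^2+\omega_{x+e}^2)\bigr).
 \end{aligned}
\]
The operator $\int\omega_x^2\,dx$ is a bounded multiple of the identity.
Apply~\eqref{eq:hardy} at $x+e$ to $g_x$, integrate over $x$, and
use~\eqref{eq:brenier}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
The first assertions follow from Lemma~\ref{lem:map}(a) and (d). For
$n<n_1$, \eqref{eq:entropy-estimate} follows from data processing. For
$n\ge n_1$, convexity and $\mu P^n=\mu$ give
\[
 H(\rho P^n|\mu)\le
 \E_\mu H\bigl(P^n(Y+v(Y),\cdot)\,|\,P^n(Y,\cdot)\bigr).
\]
Insert Proposition~\ref{prop:two-points} and apply Lemma~\ref{lem:hardy}
to each $e=x'-x$. These values of $e$ fill an area at most $Cn^2$, so the
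right side is at most $Cn^{-2}\mathcal E$.
\end{proof}

\appendix
\section{Covariance estimates at large mass}\label{app:cov}

\begin{lemma}\label{lem:covariance}
There are $a_0\in(0,1]$ and $\kappa\ge16$, depending only on $\beta,m,z$,
such that for $\eps\le1\le L$ and $t\ge\kappa$ the
bounds~\eqref{eq:cov-bound} hold with a regular kernel $K_t$.
\end{lemma}

\begin{proof}
The matrix $D\mean_t(h)$ is the covariance operator of the sine-Gordon
measure with mass $\bar m=(m^2+t)^{1/2}$ and external field $h$. Its
entries are nonnegative by FKG. Put $\bar A=A+t$, $Q_s=e^{-s\bar A/2}$ and
$C_s=\int_0^sQ_{s'}^2\,ds'$. Define $V_s$ by convolving $e^{-V_0}$ with
the Gaussian measure $\mathcal N(0,C_s)$ to obtain $e^{-V_s}$.

We use the following result of Radu. It is the bound (3.8)
of~\cite{Radu}, propagated from the lattice scale by Proposition~3.1
there and written in physical units. There are $M\ge2$,
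$c_\beta\in(0,1]$ and $C_\beta$, depending only on $\beta$, with the
following property. Let $r_j=\eps M^j$, $s_j=r_j^2-\eps^2$,
$F_j=V_{s_j}(Q_{s_j}\cdot)$ and
$(\bar H_j)_{xx'}=\sup_\varphi|(\Hess F_j(\varphi))_{xx'}|$. Then
\begin{equation}\label{eq:radu-hessian}
 \sum_{x'}e^{c_\beta|x-x'|/r_j}(\bar H_j)_{xx'}\le C_\beta|z|r_j^{\alpha-2}
 \quad\text{if }r_j\le c_\beta\min\{\bar m^{-1},L\},\
 |z|r_j^\alpha\le c_\beta .
\end{equation}
For $j=0$ the Hessian is diagonal and the bound needs no hypothesis. Each
$\bar H_j$ is a kernel.

Take $a_0=c_\beta$ and $\|K\|_*=\sum_xe^{a_0|x|}K_{0x}$, a
submultiplicative norm on kernels. Let $p_s=\eps^{-2}(e^{s\Delta})_{0\,\cdot}$.
For $\eps\le1\le L$ and $0\le b\le2$, the exponential moments and the
diagonal bound of the random walk give
\[
 \|e^{b|\cdot|}p_s\|_1\le4e^{2b^2s},\qquad \max p_s\le C(1+s^{-1}).
\]
Thus $\|e^{a_0|\cdot|}p_s\|\le C(1+s^{-1/2})e^{4s}$. Integrating in $s$
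shows that, for $t\ge16$, the kernel $\bar A^{-1}$ is regular,
$\|\bar A^{-1}\|_*\le C\bar m^{-2}$ and $\|C_s\|_*\le Cs$.

Let $J$ be the largest $j$ with $r_j\le c_\beta/\bar m$, or $J=0$ if there
is none. Then $r_J\ge c/\bar m$, and for large $\kappa$ the
bound~\eqref{eq:radu-hessian} holds for all $j\le J$. Put
$T_j=Q_{s_{j+1}-s_j}$ and $\Sigma_j=C_{s_{j+1}-s_j}$ for $j<J$, and
$\Sigma_J=\bar A^{-1}$. We have
\[
 \sum_{j\le J}Q_{s_j}^2\Sigma_j=\bar A^{-1},\qquad
 \sum_{j\le J}\|\Sigma_j\bar H_j\|_*
 \le C\sum_{j<J}r_j^\alpha+C\bar m^{-2}r_J^{\alpha-2}\le Ct^{-\alpha/2}.
\]
Increase $\kappa$ so that the last quantity is at most $1/2$. Then
$R_j=(1-\Sigma_j\bar H_j)^{-1}$ is a kernel which dominates the identity,
and $E=\prod_{j\le J}R_j^2$ satisfies $\|E\|_*\le1+Ct^{-\alpha/2}$.

Consider the measure proportional to $e^{-F_j}\mathcal N(b,\Sigma_j)$,
for any field $b$. It is reversible for the diffusion with drift
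$-(\psi-b+\Sigma_j\nabla F_j)$ and noise covariance $2\Sigma_j$. Write
$\mathcal P_s$ for the semigroup. The derivative of the flow is bounded
entrywise by $e^{-s(1-\Sigma_j\bar H_j)}$. Suppose that $|\nabla f|\le v$
and $|\nabla g|\le w$ for fixed fields $v,w$. Then
\begin{equation}\label{eq:one-scale}
 |\Cov(f,g)|
 =\Bigl|\int_0^\infty\E\langle\nabla f,\Sigma_j\nabla\mathcal P_sg\rangle\,ds\Bigr|
 \le\langle v,\Sigma_jR_jw\rangle .
\end{equation}
Apply this to the coordinates of $\nabla F_j$ in the identity
$\nabla_b\E f=\E\nabla f-\Cov(f,\nabla F_j)$ to get
\begin{equation}\label{eq:one-scale-gradient}
 |\nabla_b\E f|\le v+\bar H_j\Sigma_jR_jv=R_jv .
\end{equation}

Now sample $\psi_J$ from the measure proportional to
$e^{-F_J}\mathcal N(Q_{s_J}^{-1}\bar A^{-1}h,\Sigma_J)$. For
$j=J-1,\dots,0$, sample $\psi_j$ from the measure proportional to
$e^{-F_j}\mathcal N(T_j\psi_{j+1},\Sigma_j)$. The normalizing constant of
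the latter is $e^{-F_{j+1}(\psi_{j+1})}$, so the weights telescope. Hence
the law of $\psi_0$ is proportional to
$e^{-V_0}\mathcal N(\bar A^{-1}h,\bar A^{-1})$, which is the measure whose
covariance we want.

For $v,w\ge0$, let $f_j$ and $g_j$ be the conditional means of
$\langle v,\psi_0\rangle$ and $\langle w,\psi_0\rangle$ given $\psi_j$.
By~\eqref{eq:one-scale-gradient},
$|\nabla f_j|\le Q_{s_j}R_0\cdots R_{j-1}v$, and similarly for $g_j$.
Decompose the covariance over the $J+1$ sampling steps and
use~\eqref{eq:one-scale} in each. This gives
\[
 \langle v,D\mean_t(h)w\rangle
 \le\sum_{j\le J}\langle v,Q_{s_j}^2\Sigma_jEw\rangle
 =\langle v,\bar A^{-1}Ew\rangle .
\]
The kernel $K_t=\bar A^{-1}E$ is regular by Young's inequality, and
$\|K_t\|_\op\le t^{-1}\|E\|_*$.
\end{proof}

\end{document}
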